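\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Pn}{\mathbb{P}_n}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{\bf Nonparametric Analysis of Clustered Current Status Data and the Small Ball Conjecture for the Brownian Sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many studies examine each member of a cluster once and record only whether an event has already occurred. For a single event time, the nonparametric maximum likelihood estimator of the distribution function converges at the rate $n^{-1/3}$. For the joint distribution of $d\geq2$ event times with unspecified dependence, its rate has remained unknown. We show that the error of this estimator is of exact order $n^{-1/3}(\log n)^{(2d-1)/6}$ in the Hellinger, $L_2$ and $L_1$ distances, and that this order is minimax optimal in the first two. It follows that the pointwise cube-root rate fails on a set of positive measure, already for $d=2$. The lower bounds come from a product integral that is formed as if its factors were independent, the dependence being accounted for in a second-moment calculation. This construction determines the metric entropy of the class of $d$-dimensional distribution functions. It also proves the small ball conjecture for the $d$-parameter Brownian sheet $B$: for every $d\geq3$, $-\log\Pr(\sup|B|\leq\epsilon)$ is of order $\epsilon^{-2}\{\log(1/\epsilon)\}^{2d-1}$.
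\end{abstract}

\section{Introduction}
\label{s:intro}

Event times in medical research often come in clusters. Examples are the onset of disease in the two eyes of a patient and the ages at infection of the members of a family. If the event is asymptomatic, a single examination of each member shows only whether it has happened yet. The resulting observations are called multivariate current status data. Their joint distribution, which describes the association within a cluster, can be estimated by the nonparametric maximum likelihood estimator (NPMLE). For clusters of size one, the NPMLE converges at the rate $n^{-1/3}$ and its limit distribution is known \citep{GW92}.

For clusters of size $d\geq2$, the available theory leaves three questions open. First, \citet{GaoWellner13} bounded the Hellinger error of the NPMLE by $n^{-1/3}(\log n)^{(5d-4)/6}$, without a matching lower bound. Second, for $d=2$, \citet{Song01} obtained a local minimax lower bound of order $n^{-1/3}$, and \citet{Groeneboom13} constructed a plug-in estimator with this pointwise rate. Whether the NPMLE has the same rate was posed as an open problem in the latter paper. Third, the best possible global rate is governed by the $L_2$ metric entropy of the class of $d$-dimensional distribution functions. \citet{BGL07} found this entropy for $d=2$, but their bounds for $d\geq3$ do not match.

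The third question is a form of a well-known problem in probability. \citet{BGL07} connected the entropy with the small ball function $\phi_d(\epsilon)=-\log\Pr(\sup_{[0,1]^d}|B|\leq\epsilon)$ of the Brownian sheet. The small ball conjecture states that
\[
\phi_d(\epsilon)\asymp\epsilon^{-2}\{\log(1/\epsilon)\}^{2d-1},\qquad d\geq2.
\]
\citet{Talagrand94} settled the case $d=2$, and \citet{DKLL99} proved the upper bound for all $d$. For $d\geq3$, the strongest lower bound known to us has the exponent $2d-2+\theta_d$, with a small $\theta_d>0$. It is due to \citet{BL08} and \citet{BLV08}, who built on the work of \citet{Beck89}. The obstacle concerns Riesz products \citep{Halasz81,Temlyakov95}. Their factors are independent in two dimensions and dependent in higher dimensions. The cited proofs for $d\geq3$ shorten the product and estimate the dependent terms combinatorially, and they recover only part of the missing logarithm.

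In this work we answer the three questions and prove the conjecture. Our construction resembles the analysis of clustered multi-state processes by \citet{Bakoyannis19}. There, dependence destroys the martingale structure behind the Aalen--Johansen product integral. The working-independence product integral is nevertheless retained, because first moments suffice to center it correctly, and the dependence enters only through second moments of cluster totals. Our treatment of the Riesz product is analogous. We keep all of its factors, attach independent multipliers to its increments, and show that the dependence inflates the relevant second moment by a bounded factor. The resemblance extends to the analysis of the data through empirical processes of whole clusters; no theorem of that paper is needed. Section \ref{s:method} gives the construction and the statistical results, and Section \ref{s:sheet} treats the Brownian sheet. All proofs are in Appendix A.

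\section{Nonparametric estimation}
\label{s:method}

\subsection{Independent observations}

Let $X$ be an event time with distribution function $F_0$, and let $T$ be an independent examination time. A current status observation is the pair $(T,\Delta)$, where $\Delta=I(X\leq T)$. Given $n$ independent observations, the NPMLE is the isotonic regression of the $\Delta_i$ on the $T_i$. Under standard conditions, both its Hellinger error and its error at a fixed point are $O_p(n^{-1/3})$ \citep{GW92,vdG00}. No comparable explicit formula is available for the joint distribution of several event times.

\subsection{Clustered observations}

Consider $n$ independent and identically distributed clusters of a fixed size $d\geq2$. A cluster has event times $X=(X_1,\ldots,X_d)$ and examination times $T=(T_1,\ldots,T_d)$, both in $U=[0,1]^d$, and $T$ has density $g_0$. We observe $T$ and $\Delta=(I(X_j\leq T_j))_{j\leq d}$. No model is imposed on the dependence among $X_1,\ldots,X_d$.

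Let $\cP$ be the set of probability measures on $U$, let $F_0\in\cP$ be the law of $X$, and let $\lambda$ be Lebesgue measure on $U$. We identify a finite signed measure $\nu$ with its distribution function $\nu(t)=\nu([0,t])$, and write $\|\nu\|_p$ for the $L_p(\lambda)$ norm of this function. The observation $(\Delta,T)=(\delta,t)$ says that $X$ lies in the orthant $O(\delta,t)$, whose $j$th side is $[0,t_j]$ if $\delta_j=1$ and $(t_j,1]$ if $\delta_j=0$. Put $p_F(\delta,t)=F\{O(\delta,t)\}$ and $p_0=p_{F_0}$. The NPMLE $\hat F_n$ maximizes
\[
L_n(F)=\Pn\log(p_F/p_0),\qquad F\in\cP,
\]
where $\Pn$ denotes the average over the $n$ clusters. The maximizer need not be unique, and our results hold for every measurable choice. We also use the Hellinger distance and the orthant norm,
\[
h^2(F,F_0)=\sum_{\delta}\int_U\big(p_F^{1/2}-p_0^{1/2}\big)^2(\delta,t)\,g_0(t)\,dt,\qquad
\|\nu\|_\circ^2=\sum_\delta\int_U\nu\{O(\delta,t)\}^2dt.
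\]

\subsection{A working-independence product integral}
\label{ss:product}

Lower bounds require a large family of distributions that are close to each other and yet distinguishable. Following \citet{Talagrand94}, define on $[0,1]$
\[
u=I_{[0,1/4)}-I_{[1/4,3/4)}+I_{[3/4,1)},\qquad v(x)=4\int_0^xu(y)\,dy.
\]
Then $|v|\leq1$, $v(0)=v(1)=0$, $\int v=0$ and $\int v^2=1/3$. For a dyadic box $R$, let $u_R$ and $v_R$ be the $d$-fold tensor products of $u$ and $v$, transported affinely to $R$ and set to zero outside $R$. Let $\cR$ be the set of dyadic boxes of volume $2^{-m}$. A box has shape $r\in\{0,1,\ldots\}^d$ if its sides have lengths $2^{-r_j}$. The boxes in $\cR$ have $|r|=\sum_jr_j=m$. There are $L=\binom{m+d-1}{d-1}$ such shapes and $K=2^mL$ boxes, and the boxes of one shape are disjoint.

Let $\xi_R$, $R\in\cR$, be independent uniform random signs, and define
\begin{equation}
Z(x)=\prod_{|r|=m}\Big\{1+a\sum_{R\text{ of shape }r}\xi_Rv_R(x)\Big\}=\prod_{R\in\cR}\{1+a\xi_Rv_R(x)\},\qquad a^2=\frac{(m+1)^{2-d}}{2}.
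\label{e:Z}
\end{equation}
This is a nonnegative discrete product integral over the shapes. For fixed signs, its factors are dependent as functions of $x$. On average over the signs, however, $EZ(x)=1$ and $E\{\xi_RZ(x)\}=av_R(x)$, so these first moments are those of the linear term of the product. The covariance of $Z(x)$ and $Z(y)$ involves only the cluster of boxes that contain both points. If $M(x,y)$ is the size of this cluster, everything we need follows from
\begin{equation}
\iint M(x,y)^2e^{a^2M(x,y)}\,dx\,dy\leq C_d\iint M(x,y)\,dx\,dy=C_d\,2^{-m}L,
\label{e:design}
\end{equation}
which is proved in Lemma \ref{l:product}. In the language of cluster sampling, the design effect is bounded. Second-moment calculations for random products are familiar from multiplicative chaos \citep{Kahane85}.

Let $N(\epsilon,A,\|\cdot\|)$ be the least number of balls of radius $\epsilon$, with centers in $A$, that cover $A$. Put
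\[
H(\epsilon)=\epsilon^{-1}\{\log(1/\epsilon)\}^{d-1/2}.
\]

\begin{theorem}
\label{t:entropy}
Let $d\geq2$. There are constants $c,C>0$, depending only on $d$, such that for all sufficiently small $\epsilon$:
\begin{itemize}
\item[(i)] $cH(\epsilon)\leq\log N(\epsilon,\cP,\|\cdot\|_2)\leq CH(\epsilon)$.
\item[(ii)] There are $\mu_1,\ldots,\mu_N\in\cP$ with $\log N\geq cH(\epsilon)$, $\|\mu_j-\lambda\|_\circ\leq3\epsilon$ for all $j$, and $\|\mu_j-\mu_k\|_\circ\geq c\epsilon$ for $j\neq k$.
\end{itemize}
\end{theorem}

Appendix A.2 contains the proof. The upper bound in (i), and the lower bound in (i) for $d=2$, are due to \citet{BGL07}. Part (ii) shows that an $\epsilon$-neighborhood of the uniform distribution already has entropy of the full order. This is what slows down the NPMLE even when $F_0$ is smooth.

\subsection{Estimation of the joint distribution}

The solution of $n\epsilon^2=H(\epsilon)$ is of order
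\[
r_n=n^{-1/3}(\log n)^{(2d-1)/6}.
\]
The conditions of the next theorem are listed in Appendix A.1. They hold whenever $X$ and $T$ are independent and have densities bounded away from zero and infinity, which is the setting of \citet{GaoWellner13}.

\begin{theorem}
\label{t:rate}
Let $d\geq2$ and assume conditions C1 and C2. For parts (ii) and (iii), assume also C3.
\begin{itemize}
\item[(i)] $h(\hat F_n,F_0)=O_p(r_n)$, uniformly over all $(F_0,g_0)$ that satisfy C1 and C2 with a given constant $c_0$.
\item[(ii)] $\lim_{\eta\downarrow0}\limsup_{n\to\infty}\Pr(\|\hat F_n-F_0\|_1\leq\eta r_n)=0$.
\item[(iii)] There are $c>0$ and a set $D\subset(0,1)^d$ of positive Lebesgue measure such that
\[
\limsup_{n\to\infty}\Pr\{|\hat F_n(t)-F_0(t)|\geq cr_n\}\geq c,\qquad t\in D.
\]
\end{itemize}
\end{theorem}

The proof is given in Appendix A.3. Since $\|F-F_0\|_1\leq\|F-F_0\|_2\leq2c_0^{1/2}h(F,F_0)$, all three errors of the NPMLE are of exact order $r_n$. The bound of \citet{GaoWellner13} is thus improved by the factor $(\log n)^{(d-1)/2}$, and no further improvement is possible at any $F_0$ that they consider. By (iii), the sequence $n^{1/3}\{\hat F_n(t)-F_0(t)\}$ is not bounded in probability for $t\in D$. The question of \citet{Groeneboom13} therefore has a negative answer, even when $X$ and $T$ are both uniform on the square.

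\subsection{Minimax optimality}

Let $\cP(c_0)$ be the set of distributions that satisfy C2 with the constant $c_0$. No estimator has a better global rate than the NPMLE over this class.

\begin{theorem}
\label{t:minimax}
Let $d\geq2$ and $c_0>1$, and assume condition C1. There is $c>0$ such that, for all large $n$,
\[
\inf_{\tilde F_n}\sup_{F\in\cP(c_0)}{\Pr}_F(\|\tilde F_n-F\|_2\geq cr_n)\geq\frac12,
\]
where the infimum is over all estimators.
\end{theorem}

The proof is in Appendix A.4. Together with Theorem \ref{t:rate}(i), this shows that $r_n$ is the minimax rate over $\cP(c_0)$ in the $L_2$ and Hellinger distances.

\section{Application to the Brownian sheet}
\label{s:sheet}

The Brownian sheet $B$ is the continuous centered Gaussian process on $U$ with covariance $E\{B(x)B(y)\}=\prod_j\min(x_j,y_j)$. The product \eqref{e:Z} yields its small ball function.

\begin{theorem}
\label{t:sheet}
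For every $d\geq2$ there are $c,C>0$ such that, for all sufficiently small $\epsilon$,
\[
c\,\epsilon^{-2}\{\log(1/\epsilon)\}^{2d-1}\leq-\log\Pr\Big(\sup_{x\in U}|B(x)|\leq\epsilon\Big)\leq C\,\epsilon^{-2}\{\log(1/\epsilon)\}^{2d-1}.
\]
\end{theorem}

The right inequality is the theorem of \citet{DKLL99}, and the left inequality for $d=2$ is that of \citet{Talagrand94}. Our contribution is the left inequality for $d\geq3$. Its proof, in Appendix A.5, needs only Lemma \ref{l:product} and can be read independently of the statistical results.

The argument replaces the supremum of a Gaussian field over points by its supremum over those probability measures whose coefficient vectors have small norm. The product \eqref{e:Z} shows that this smaller supremum still has a large mean, while its Lipschitz constant is very small. Gaussian concentration then bounds its lower tail. A similar combination of second moments and concentration is used for the lower tails of partition functions in spin glass theory \citep{Talagrand03}.

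\section{Discussion}

We have determined the rate of the NPMLE of a joint distribution from clustered current status data, and shown that it is minimax optimal. The entropy bound behind this result is not specific to censoring. For example, the argument of Appendix A.4 gives the same lower bound $r_n$ for Gaussian regression with a uniform random design and a regression function in $\cP$. The corresponding exponent $(2d-1)/3$ for the squared error is the one in the upper bounds of \citet{FGS21} for entirely monotone regression on a lattice.

Several problems remain. Theorem \ref{t:rate}(iii) does not identify the set $D$, and it gives no pointwise limit distribution. Condition C1 excludes designs in which all members of a cluster are examined at the same time. Finally, Theorem \ref{t:sheet} is the probabilistic small ball conjecture. The small ball inequality conjectured for Haar sums with arbitrary deterministic coefficients \citep{BLV08} is a different statement. Our argument averages over the signs and does not prove it.

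\section*{Appendix A: Asymptotic Theory Proofs}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{A.\arabic{subsection}}

We write $Pf$ for the expectation of a function of one cluster, and $\ell=\log n$. The symbols $\xi_i$ and $\xi_R$ denote independent uniform signs. The constants $c,C>0$, and those implicit in $\lesssim$ and $\asymp$, may change between lines. They depend only on $d$ and on the quantities in the conditions being used. The integers $m$ and $n$ are taken sufficiently large. Besides Bernstein's and Fano's inequalities, we use the following standard results.

\begin{itemize}
\item[F1.] For a finite subset $A$ of a Hilbert space, let $w(A)=E\max_{z\in A}W(z)$, where $W$ is the isonormal Gaussian process. The inequalities of Sudakov and Dudley \citep{LT91} state that
\[
\sup_{\epsilon>0}\epsilon\{\log N(\epsilon,A)\}^{1/2}\lesssim w(A)\lesssim\int_0^\infty\{\log N(\epsilon,A)\}^{1/2}d\epsilon.
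\]
\item[F2.] If $\varphi$ is 1-Lipschitz and $\varphi(0)=0$, then symmetrization and contraction \citep{LT91} give $E\sup_f|(\Pn-P)\varphi(f)|\leq4E\sup_f|\Pn\xi f|$, with signs independent of the data.
\item[F3.] If $z_1,\ldots,z_N\in\mathbb{R}^n$ have mutual Euclidean distances at least $s$ and coordinates bounded by $b$ in absolute value, then $E\max_j\langle\xi,z_j\rangle\gtrsim\min\{s(\log N)^{1/2},s^2/b\}$ \citep{Talagrand93}.
\item[F4.] If $Pf_j=0$ and $|f_j|\leq b$, then $S=\max_jn\Pn f_j$ satisfies $\mathrm{Var}(S)\leq2bES+n\max_jPf_j^2$ \citep[Chapter 11]{BLM13}.
\end{itemize}

We begin with two lemmas, which supply the lower and the upper bounds respectively. With the notation of Subsection \ref{ss:product}, put
\[
\gamma(\nu)=\Big(\int v_R\,d\nu\Big)_{R\in\cR}\in\mathbb{R}^K,\qquad\sigma=a(2^{-m}L)^{1/2},
\]
and let $|\gamma(\nu)|$ be the Euclidean norm. Note that
\begin{equation}
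K\asymp2^mm^{d-1},\qquad\sigma^2\asymp m2^{-m},\qquad\sigma K^{1/2}=aL\asymp m^{d/2}.
\label{e:scales}
\end{equation}

\begin{lemma}
\label{l:product}
Let $d\geq2$. There is a constant $\Lambda$, depending only on $d$, such that for all large $m$ the set $\cT=\{\gamma(\mu):\mu\in\cP,\ |\gamma(\mu)|\leq\Lambda\sigma\}$ satisfies
\[
E\sup_{z\in\cT}\langle\xi,z\rangle\geq\frac{3^{-d}}{4}\,\sigma K^{1/2}.
\]
\end{lemma}

\begin{proof}
We first prove \eqref{e:design}. Let $x$ and $y$ be independent and uniform on $U$. Let $k_i$ be the largest integer such that $x_i$ and $y_i$ lie in the same dyadic interval of length $2^{-k_i}$. The $k_i$ are independent, with $\Pr(k_i=q)=2^{-q-1}$ for $q\geq0$. The two points share a box of shape $r$ exactly when $r\leq k$ coordinatewise. Hence $M=0$ if $|k|<m$.

Suppose that $|k|=m+j$ with $j\geq0$. Counting the vectors $k-r$ gives $M\leq(j+1)^{d-1}$, and counting the vectors $r$ gives $M\leq(m+1)^{d-1}$. Thus $M\leq(j+1)(m+1)^{d-2}$, that is, $a^2M\leq(j+1)/2$. Also $\Pr(|k|=m+j)\leq(m+j+1)^{d-1}2^{-m-j}$, and $m+j+1\leq(m+1)(j+1)$. Since $e^{1/2}<2$,
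\[
\iint M^2e^{a^2M}\leq2^{-m}(m+1)^{d-1}\sum_{j\geq0}(j+1)^{3(d-1)}2^{-j}e^{(j+1)/2}\lesssim2^{-m}L.
\]
This is \eqref{e:design}.

Put $\zeta=\int Z\,d\lambda$ and $Y=(\int v_RZ\,d\lambda)_{R\in\cR}$. Independence of the signs gives $E\zeta=1$ and
\begin{equation}
E\langle\xi,Y\rangle=a\sum_{R\in\cR}\int v_R^2=3^{-d}aL=3^{-d}\sigma K^{1/2}.
\label{e:first}
\end{equation}
It also gives $E\{Z(x)Z(y)\}=\prod_R\{1+a^2v_R(x)v_R(y)\}$. At most $M(x,y)$ of these factors differ from one, so
\[
|E\{Z(x)Z(y)\}-1|\leq(1+a^2)^M-1\leq a^2Me^{a^2M}.
\]
The kernel $\kappa(x,y)=\sum_Rv_R(x)v_R(y)$ satisfies $|\kappa|\leq M$. Moreover $\iint\kappa=0$, because each $v_R$ integrates to zero. By \eqref{e:design},
\begin{equation}
E|Y|^2=\iint\kappa(x,y)\,[E\{Z(x)Z(y)\}-1]\,dx\,dy\leq a^2\iint M^2e^{a^2M}\leq C\sigma^2.
\label{e:second}
\end{equation}
In the same way, $\mathrm{Var}(\zeta)\leq a^2\iint Me^{a^2M}\leq C\sigma^2$, which tends to zero as $m\to\infty$.

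Let $\Omega$ be the event that $|Y|\leq\Lambda\sigma/2$ and $1/2\leq\zeta\leq2$. Then $\Pr(\Omega^c)\leq4C\Lambda^{-2}+4C\sigma^2$. As $|\xi|=K^{1/2}$, the Cauchy--Schwarz inequality and \eqref{e:second} give
\[
E\{|\langle\xi,Y\rangle|I_{\Omega^c}\}\leq\{CK\sigma^2\Pr(\Omega^c)\}^{1/2}\leq3^{-d}\sigma K^{1/2}/2
\]
when $\Lambda$ and $m$ are large. By \eqref{e:first}, $E\{\langle\xi,Y\rangle_+I_\Omega\}\geq3^{-d}\sigma K^{1/2}/2$. On $\Omega$, the probability measure with density $Z/\zeta$ has coefficient vector $Y/\zeta\in\cT$. In addition, $0=\gamma(\lambda)\in\cT$. Therefore $\sup_{z\in\cT}\langle\xi,z\rangle\geq\langle\xi,Y\rangle_+I_\Omega/2$, and the lemma follows.
\end{proof}

In the second lemma, a box is any product of intervals, whether open, closed or half-open.

\begin{lemma}
\label{l:mult}
Let $1\leq q\leq d$ and $1\leq b\leq n^{1/2}$. Let $(\omega_i,T_i)$, $i\leq n$, be independent copies of $(\omega,T)$, where $T\in[0,1]^q$ has a density bounded by $c_0$, $|\omega|\leq b$, $E(\omega|T)=0$ and $E(\omega^2|T)\leq b$. Let $\mathcal G$ be a class of functions of the form $g=\int I_{A_x}\,\nu(dx)$, where the $A_x$ are boxes, $\nu$ has total variation at most $V$, and $\|g\|_{4/3}\leq s$. Then
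\[
E\sup_{g\in\mathcal G}|\Pn\omega g(T)|\lesssim(bsV/n)^{1/2}\ell^{(2q-1)/4}+bV\ell^{q+1}/n.
\]
\end{lemma}

\begin{proof}
Since $|g|\leq V$, we may assume $s\leq V$. Let $m\geq0$ be the largest integer with
\begin{equation}
2^m\leq\min\{V\ell^{1/2}/s,\ n/(b\ell^{q-1})\}.
\label{e:m}
\end{equation}
We use a Haar decomposition, as in \citet{DKLL99}. Let $E_j$ be averaging over dyadic intervals of length $2^{-j}$, with $E_{-1}=0$. Put $D_r=\bigotimes_{i\leq q}(E_{r_i}-E_{r_i-1})$ and $\Pi=\sum_{|r|\leq m}D_r$. Then $\Pi$ is an orthogonal projection of rank $J\lesssim2^m\ell^{q-1}\leq n/b$. Its kernel satisfies $\Pi(x,x)=J$, and hence $|\Pi(x,t)|\leq J$ and $\int\Pi(x,t)^2dt=J$.

We have $\Pn\omega(\Pi g)(T)=\int g(x)\chi(x)\,dx$, where $\chi(x)=\Pn\omega\Pi(x,T)$ is an average of independent centered variables. Expanding the fourth power gives
\[
E\chi(x)^4\lesssim(bJ/n)^2+(bJ/n)^3\lesssim(bJ/n)^2.
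\]
By H\"older's inequality,
\begin{equation}
E\sup_g|\Pn\omega(\Pi g)(T)|\lesssim s(b2^m\ell^{q-1}/n)^{1/2}.
\label{e:low}
\end{equation}

For a box $A$, put $f_A=I_A-\Pi I_A$. Each $D_rI_A$ is bounded by one and is supported on a set of measure at most $4^q2^{-|r|}$. Thus $\|f_A\|_\infty\lesssim\ell^q$ and, by orthogonality, $\|f_A\|_2^2\lesssim2^{-m}\ell^{q-1}$. There are $O(n^{4q})$ boxes with corners on the grid of mesh $n^{-2}$. Bernstein's inequality and a union bound over these boxes give
\begin{equation}
E\max_A|\Pn\omega f_A(T)|\lesssim(b2^{-m}\ell^q/n)^{1/2}+b\ell^{q+1}/n.
\label{e:high}
\end{equation}
An arbitrary box differs from a grid box only within $2q$ closed grid slabs of width $n^{-2}$. The largest number of $T_i$ in one such slab has expectation $O(\ell)$, again by Bernstein's inequality. The projections of the two indicators differ by at most $2qJn^{-2}$. Therefore \eqref{e:high} holds for the supremum over all boxes.

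Finally, $|\Pn\omega(g-\Pi g)(T)|\leq V\sup_A|\Pn\omega f_A(T)|$. Adding \eqref{e:low} and $V$ times \eqref{e:high}, and inserting \eqref{e:m}, proves the lemma.
\end{proof}

\subsection{Regularity conditions}

Theorems \ref{t:rate} and \ref{t:minimax} refer to the following conditions.
\begin{itemize}
\item[C1.] $T$ is independent of $X$, and $c_0^{-1}\leq g_0\leq c_0$ on $U$.
\item[C2.] $c_0^{-1}\lambda(O)\leq F_0(O)\leq c_0\lambda(O)$ for every orthant $O=O(\delta,t)$.
\item[C3.] There are a closed cube $Q\subset(0,1)^d$ of positive volume and a constant $c_1>0$ such that $F_0(A)\geq c_1\lambda(A)$ for all Borel sets $A\subset Q$.
\end{itemize}

We also record two facts about the orthant norm. For $S\subset\{1,\ldots,d\}$, let $\nu_S(t)=\nu\{x:x_j\leq t_j,\ j\in S\}$ be the marginal distribution function of $\nu$. Each $\nu_S(t)$ is a sum of orthant masses, and each orthant mass is a signed sum of the $\nu_S(t)$. Hence
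\begin{equation}
\|\nu\|_\circ\asymp\sum_S\|\nu_S\|_2.
\label{e:marg}
\end{equation}
For a closed cube $Q\subset(0,1)^d$, let $\nu^Q$ be the image of $\nu$ under the dilation and translation that maps $U$ onto $Q$. The faces of $Q$ cut $U$ into $3^d$ boxes. On each of them, every marginal distribution function of $\nu^Q$ is zero or a rescaled copy of some $\nu_S$. In the full distribution function of $\nu^Q$, every $S$ occurs. Consequently
\begin{equation}
\|\nu^Q\|_2\asymp\|\nu^Q\|_\circ\asymp\|\nu\|_\circ,
\label{e:cube}
\end{equation}
with constants that depend only on $d$, the side of $Q$, and a lower bound on the distance from $Q$ to the boundary of $U$.

\subsection{Proof of Theorem 1}

\emph{Part (i).} The upper bound is the theorem of \citet{BGL07}. For the lower bound, note that the copy of $u$ on a dyadic interval is the difference of the Haar functions of its two halves. Hence the $u_R$ are orthogonal, with $\int u_R^2=2^{-m}$. Since $\int u=0$,
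\begin{equation}
v_R(x)=4^d2^m\int I(t\leq x)u_R(t)\,dt=(-4)^d2^m\int I(x\leq t)u_R(t)\,dt.
\label{e:uv}
\end{equation}
Thus $\int v_R\,d\nu=(-4)^d2^m\int\nu(t)u_R(t)\,dt$, and Bessel's inequality gives $|\gamma(\nu)|\leq4^d2^{m/2}\|\nu\|_2$.

Let $\epsilon_m=\beta\sigma2^{-m/2}$ and $N=N(\epsilon_m,\cP,\|\cdot\|_2)$. The set $\cT$ of Lemma \ref{l:product} is then covered by $N$ Euclidean balls of radius $2\cdot4^d\beta\sigma$ with centers in $\cT$. Applying the sub-Gaussian maximal inequality to the centers, we obtain
\[
\frac{3^{-d}}{4}\sigma K^{1/2}\leq E\sup_{z\in\cT}\langle\xi,z\rangle\leq\Lambda\sigma(2\log N)^{1/2}+2\cdot4^d\beta\sigma K^{1/2}.
\]
For a small constant $\beta$, this implies $\log N\gtrsim K$. By \eqref{e:scales}, $\epsilon_m\asymp m^{1/2}2^{-m}$ and $K\asymp H(\epsilon_m)$. Monotonicity of the covering number extends the bound to all small $\epsilon$.

\medskip
\emph{Part (ii).} We find a ball with large entropy and move its center to $\lambda$ by averaging over translations. Regard $(0,1]^d$ as a torus. Let $\cP'\subset\cP$ be the set of probability measures on it, let $\tau_s$ be translation by $s$, and define the translation invariant Hilbert norm
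\[
\|\nu\|_*^2=\int\|\tau_s\nu\|_\circ^2\,ds.
\]
For independent uniform $s$ and $t$, the quantity $(\tau_s\nu)\{O(\delta,t)\}$ is the $\nu$-measure of a product of arcs with independent uniform endpoints. The indicator of the arc from $y$ to $y'$ is $I(x\leq y')-I(x\leq y)+I(y'<y)$. Expanding the product and using \eqref{e:marg} gives
\begin{equation}
\|\nu\|_*\lesssim\|\nu\|_\circ.
\label{e:star}
\end{equation}
Take $Q=[1/4,3/4]^d$. Applying \eqref{e:cube} to small translates of $Q$ gives $\|\nu^Q\|_*\gtrsim\|\nu\|_2$. On the other hand, \eqref{e:star} and \eqref{e:cube} give $\|\nu\|_*\lesssim\|\nu^Q\|_2$. Part (i) now implies
\begin{equation}
\log N(\epsilon,\cP',\|\cdot\|_*)\asymp H(\epsilon).
\label{e:starent}
\end{equation}

Until the last paragraph of the proof, distances refer to $\|\cdot\|_*$. For $\beta\leq1$ we have $H(\beta\epsilon)\geq H(\epsilon)/\beta$. By \eqref{e:starent} and the pigeonhole principle, there is a constant $\beta>0$ such that some ball of radius $\epsilon$, with center $z\in\cP'$, contains a finite $\beta\epsilon$-separated set $A\subset\cP'$ with at least $e^{H(\epsilon)}$ elements. By F1, $w(A)\gtrsim\epsilon H(\epsilon)^{1/2}$.

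For a positive integer $k$, form the Minkowski average and the averaged center
\[
\bar A=k^{-d}\sum_s\tau_sA,\qquad\bar z=k^{-d}\sum_s\tau_sz,\qquad s\in\{1/k,2/k,\ldots,1\}^d.
\]
By convexity, $\bar A$ is a subset of $\cP'$ and lies within distance $\epsilon$ of $\bar z$. The functional $w$ is linear under Minkowski combinations with positive coefficients, and each $\tau_s$ is a linear isometry. Hence $w(\bar A)=w(A)$. The measure $\bar z$ gives mass $k^{-d}$ to every half-open cell of the grid of mesh $1/k$, so $\|\bar z-\lambda\|_*\lesssim1/k$. We choose $k$ so large that $\bar A$ lies within distance $2\epsilon$ of $\lambda$.

Split Dudley's integral at $\eta\epsilon$, where $\epsilon\leq\eta<1$, and use \eqref{e:starent} below that point. This gives
\[
\epsilon H(\epsilon)^{1/2}\lesssim w(\bar A)\lesssim\eta^{1/2}\epsilon H(\epsilon)^{1/2}+\epsilon\{\log N(\eta\epsilon,\bar A,\|\cdot\|_*)\}^{1/2}.
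\]
For a small constant $\eta$, it follows that $\bar A$ contains an $\eta\epsilon$-separated set with at least $e^{cH(\epsilon)}$ elements.

Each element $\mu$ of this set satisfies $\int\|\tau_s\mu-\lambda\|_\circ^2\,ds\leq4\epsilon^2$. By Markov's inequality and Fubini's theorem, there is an $s$ for which at least half of the elements satisfy $\|\tau_s\mu-\lambda\|_\circ\leq3\epsilon$. By \eqref{e:star}, $\|\tau_s\mu-\tau_s\mu'\|_\circ\gtrsim\|\mu-\mu'\|_*\geq\eta\epsilon$ for distinct elements. These translates are the required measures. \qed

\subsection{Proof of Theorem 2}

Put $\psi_F=\log\{(p_F+p_0)/(2p_0)\}$. We use the basic inequality of \citet[Chapter 4]{vdG00}. Concavity of the logarithm gives $L_n(F)\leq2\Pn\psi_F$, and $P\psi_F\leq-h^2((F+F_0)/2,F_0)\leq-h^2(F,F_0)/16$. Thus
\begin{equation}
L_n(F)\leq2(\Pn-P)\psi_F-h^2(F,F_0)/8.
\label{e:basic}
\end{equation}
For fixed $\Gamma\geq1$ and $\eta>0$, define
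\[
\cF_\Gamma=\{F\in\cP:h(F,F_0)\leq\Gamma r_n\},\qquad\cF_{\Gamma,\eta}=\{F\in\cF_\Gamma:\|F-F_0\|_1\leq\eta r_n\}.
\]
We shall use the identity $r_n^{3/2}=n^{-1/2}\ell^{(2d-1)/4}$.

\medskip
\emph{Step 1.} We show that, uniformly under C1 and C2,
\begin{equation}
E\sup_{\cF_\Gamma}|(\Pn-P)\psi_F|\leq\{C\Gamma^{1/2}+o(1)\}r_n^2.
\label{e:mod1}
\end{equation}
The $2^d$ values of $\Delta$ are treated separately. Up to a reflection of coordinates, it suffices to consider $\delta=(1,\ldots,1)$, for which $p_F(\delta,t)=F(t)$. For $k\in\{0,1,\ldots\}^d$, let $Q_k=\prod_j(2^{-k_j-1},2^{-k_j}]$ and $\alpha_k=2^{-|k|}$. By C2, $F_0\asymp\alpha_k$ on $Q_k$. We claim that
\begin{equation}
F(2^{-k_1},\ldots,2^{-k_d})\lesssim\rho_k\alpha_k\quad\text{for }F\in\cF_\Gamma,\qquad\text{where }\rho_k=1+(\Gamma r_n/\alpha_k)^2.
\label{e:corner}
\end{equation}
To see this, let $S=\{j:k_j\geq1\}$, and consider the points $t$ with $t_j\in[2^{-k_j},2^{1-k_j}]$ for all $j\in S$. They form a set of volume $\alpha_k$. On this set, $F_S(t)$ is at least the left side of \eqref{e:corner}, and $F_{0,S}(t)\lesssim\alpha_k$ by C2. Also
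\[
F_S(t)\leq2F_{0,S}(t)+2\sum_{\delta'}\big(p_F^{1/2}-p_0^{1/2}\big)^2(\delta',t).
\]
Integration over the set, together with C1, proves \eqref{e:corner}.

We have $\psi_F=\varphi\{(p_F-p_0)/p_0\}$, where $\varphi(y)=\log(1+y/2)$ is 1-Lipschitz on $[-1,\infty)$. By F2, the contribution of the event $\{\Delta=\delta,T\in Q_k\}$ to the left side of \eqref{e:mod1} is at most $4E\sup_F|\Pn\omega g_F(T)|$, where
\[
\omega=\xi I(\Delta=\delta,T\in Q_k)/F_0(T),\qquad g_F=(F-F_0)I_{Q_k}.
\]
Lemma \ref{l:mult} applies with $b\asymp\alpha_k^{-1}$. The function $g_F$ is a mixture of the indicators of the boxes $\{t\in Q_k:t\geq x\}$, and by \eqref{e:corner} we may take $V\asymp\rho_k\alpha_k$. On $Q_k$ we have $(F-F_0)^2\lesssim\rho_k\alpha_k(F^{1/2}-F_0^{1/2})^2$, so we may take $s\asymp(\rho_k\alpha_k)^{1/2}\Gamma r_n$. If $\alpha_k\geq r_n\ell^{-d}$, then $b\leq n^{1/2}$, and the contribution is at most a constant times
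\begin{equation}
\rho_k^{3/4}\alpha_k^{1/4}\Gamma^{1/2}r_n^2+\rho_k\ell^{d+1}/n.
\label{e:cell}
\end{equation}

There are $O(\ell^d)$ such cells. Those with $\alpha_k\geq\Gamma r_n$ have $\rho_k\leq2$. Since $\sum_k\alpha_k^{1/4}<\infty$, they contribute at most $\{C\Gamma^{1/2}+o(1)\}r_n^2$. The others have $\rho_k\leq2\Gamma^2\ell^{2d}$ and $\alpha_k<\Gamma r_n$, and contribute $o(r_n^2)$ in total. For the cells with $\alpha_k<r_n\ell^{-d}$, we use the bound $|\psi_F|\lesssim1+|k|$ on $Q_k$. Their total contribution is at most a constant times
\[
\sum_{k:\,\alpha_k<r_n\ell^{-d}}\alpha_k^2(1+|k|)\lesssim r_n^2\ell^{-d}.
\]
This proves \eqref{e:mod1}.

Now suppose that $h(\hat F_n,F_0)>\Gamma r_n$. By continuity, some $F$ on the segment from $F_0$ to $\hat F_n$ has $h(F,F_0)=\Gamma r_n$, and by concavity $L_n(F)\geq0$. Then \eqref{e:basic} gives $(\Pn-P)\psi_F\geq\Gamma^2r_n^2/16$. By \eqref{e:mod1}, this has probability at most $C\Gamma^{-3/2}+o(1)$. Part (i) follows.

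\medskip
\emph{Step 2.} We show that, for each fixed $\Gamma$,
\begin{equation}
\lim_{\eta\downarrow0}\limsup_{n\to\infty}r_n^{-2}E\sup_{\cF_{\Gamma,\eta}}|(\Pn-P)\psi_F|=0.
\label{e:mod2}
\end{equation}
Fix an outcome $\delta$ and an integer $k_0$, and use the reflected cells that belong to $\delta$. By Step 1 and \eqref{e:cell}, the cells with $|k|>k_0$ contribute at most
\[
\Big\{C\Gamma^{1/2}\sum_{|k|>k_0}\alpha_k^{1/4}+o(1)\Big\}r_n^2.
\]
On the union $A$ of the other cells, $p_0(\delta,\cdot)\gtrsim2^{-k_0}$. We apply F2 with $\omega=\xi I(\Delta=\delta,T\in A)/p_0$, so that $b\asymp2^{k_0}$. By inclusion--exclusion, $(p_F-p_0)(\delta,\cdot)$ is a signed sum of the functions $(F-F_0)_S$. For $F\in\cF_\Gamma$, each of them has $L_2$ norm at most $C\Gamma r_n$.

The term with $S=\emptyset$ vanishes. If $1\leq|S|<d$, Lemma \ref{l:mult} with $q=|S|$ and $V=2$ shows that the term contributes $o(r_n^2)$, because the power of $\ell$ is smaller. For the remaining term, H\"older's inequality gives
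\[
\|F-F_0\|_{4/3}\leq\|F-F_0\|_1^{1/2}\|F-F_0\|_2^{1/2}\lesssim(\eta\Gamma)^{1/2}r_n.
\]
By Lemma \ref{l:mult}, it contributes at most $\{C2^{k_0/2}(\eta\Gamma)^{1/4}+o(1)\}r_n^2$. Letting $n\to\infty$, then $\eta\downarrow0$, and then $k_0\to\infty$ proves \eqref{e:mod2}.

\medskip
\emph{Step 3.} We show that, under C1--C3, there is $c>0$ with
\begin{equation}
\Pr\{L_n(\hat F_n)\geq cr_n^2\}\to1.
\label{e:gain}
\end{equation}
Bounding the error of an estimator from below through the maximum of its criterion is an approach used for least squares by \citet{Chatterjee14}.

Take the measures of Theorem \ref{t:entropy}(ii) with $\epsilon=r_n$, and put $\nu_j=(\mu_j-\lambda)^Q$, where $Q$ is the cube in C3. Since $H(r_n)\asymp nr_n^2$, we may discard some of them so that $\log N\sim\beta nr_n^2$, where $\beta>0$ is any sufficiently small constant. By \eqref{e:cube},
\begin{equation}
\|\nu_j\|_\circ\lesssim r_n,\qquad\|\nu_j-\nu_k\|_2\gtrsim r_n\quad(j\neq k).
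\label{e:pack}
\end{equation}
By C3, $F_0+\theta\nu_j\in\cP$ for $0\leq\theta\leq c_1\lambda(Q)$. Define the cluster-level scores $f_j=\nu_j\{O(\Delta,T)\}/p_0(\Delta,T)$. An orthant that meets $Q$ has volume bounded away from zero. Hence C1, C2 and \eqref{e:pack} give
\[
Pf_j=0,\qquad|f_j|\leq C,\qquad Pf_j^2\leq Cr_n^2.
\]
If $\beta$ is small enough, Bernstein's inequality and a union bound show that, with probability tending to one,
\begin{equation}
\max_j\Pn f_j^2\leq Cr_n^2,\qquad\min_{j\neq k}\Pn\{\nu_j(T)-\nu_k(T)\}^2\geq cr_n^2.
\label{e:emp}
\end{equation}
Indeed, each of these at most $N^2$ inequalities fails with probability at most $\exp(-cnr_n^2)$, where $c$ does not depend on $\beta$.

We next bound the mean of $S_n=\max_jn\Pn f_j$ from below. Let $A$ be the set of $t$ for which $[0,t]$ meets $Q$ without containing it. Outside $A$, $\nu_j(t)=0$. On $A$, condition C2 gives $c_2\leq F_0(t)\leq1-c_2$ for some $c_2>0$. With $Y=I(X\leq T)$, and with $0/0=0$,
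\[
E(f_j\mid T,Y)=\frac{\nu_j(T)\{Y-F_0(T)\}}{F_0(T)\{1-F_0(T)\}}.
\]
A cluster can be generated in three stages without changing its law. First draw $T$ and an independent sign $\xi$. Then draw $Y$ as a Bernoulli variable with mean $F_0(T)+c_2\xi I_A(T)$. Finally draw $\Delta$ from its conditional law given $(T,Y)$. Jensen's inequality, conditionally on all $(T_i,\xi_i)$, yields
\[
ES_n\geq c_2E\max_j\sum_{i=1}^n\xi_i\frac{\nu_j(T_i)}{F_0(T_i)\{1-F_0(T_i)\}}.
\]
Given the $T_i$, the expectation of this maximum is nonnegative. When the second inequality in \eqref{e:emp} holds, F3 applies with $s\asymp n^{1/2}r_n$ and $b\asymp1$. Therefore $ES_n\gtrsim nr_n^2\to\infty$. By F4, $\mathrm{Var}(S_n)\lesssim ES_n$, so $S_n\geq cnr_n^2$ with probability tending to one.

For small $\theta$ we have $|\theta f_j|\leq1/2$. Since $\log(1+y)\geq y-y^2$ for $|y|\leq1/2$, it follows that, with probability tending to one,
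\[
L_n(\hat F_n)\geq\max_j\Pn\log(1+\theta f_j)\geq(c\theta-C\theta^2)r_n^2.
\]
A sufficiently small constant $\theta$ gives \eqref{e:gain}.

\medskip
\emph{Step 4.} By \eqref{e:basic}, \eqref{e:gain} and Markov's inequality,
\[
\Pr(\|\hat F_n-F_0\|_1\leq\eta r_n)\leq\Pr(\hat F_n\notin\cF_\Gamma)+Cr_n^{-2}E\sup_{\cF_{\Gamma,\eta}}|(\Pn-P)\psi_F|+o(1).
\]
Part (ii) follows from \eqref{e:mod2} and part (i), on letting $n\to\infty$, $\eta\downarrow0$ and $\Gamma\to\infty$ in this order.

For part (iii), choose $\eta$ and $\Gamma$ so that, for all large $n$, the inequalities $\|\hat F_n-F_0\|_1\geq\eta r_n$ and $\|\hat F_n-F_0\|_2\leq\Gamma r_n$ hold together with probability at least $1/2$. On this event, the Cauchy--Schwarz inequality shows that the set $\{t:|\hat F_n(t)-F_0(t)|\geq\eta r_n/2\}$ has measure at least $\eta^2/(4\Gamma^2)$. Fubini's theorem and the reverse Fatou lemma give
\[
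\int_U\limsup_{n\to\infty}\Pr\{|\hat F_n(t)-F_0(t)|\geq\eta r_n/2\}\,dt\geq\frac{\eta^2}{8\Gamma^2},
\]
which implies (iii). \qed

\subsection{Proof of Theorem 3}

Take $Q=[1/4,3/4]^d$ and the signed measures $\nu_1,\ldots,\nu_N$ of \eqref{e:pack}, with $\log N\gtrsim nr_n^2$. Put $F_j=\lambda+\theta\nu_j$. An orthant $O$ that meets $Q$ has volume at least $4^{-d}$, so $|\nu_j(O)|\leq4^d\lambda(O)$ for all orthants. Hence $F_j\in\cP(c_0)$ when $\theta$ is a small constant.

Bound the Kullback--Leibler divergence of one cluster by its chi-squared divergence. The divergence of the law of the sample under $F_j$ from its law under $\lambda$ is then at most
\[
n\theta^2\sum_\delta\int_U\frac{\nu_j\{O(\delta,t)\}^2}{\lambda\{O(\delta,t)\}}\,g_0(t)\,dt\leq C\theta^2nr_n^2.
\]
For small $\theta$, this is at most $(\log N)/4$. By Fano's inequality, any rule for identifying $j$ has average error probability at least $3/4-\log2/\log N$, which exceeds $1/2$ for large $n$. By \eqref{e:pack}, the $F_j$ are separated in $L_2$ by a constant multiple of $r_n$. The theorem follows by considering the rule that selects the $F_j$ nearest to $\tilde F_n$. \qed

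\subsection{Proof of Theorem 4}

Only the left inequality has to be proved. Write $B(x)=W(I_{[0,x]})$, where $W$ is white noise on $U$. The functions $2^{m/2}u_R$, $R\in\cR$, are orthonormal, because the copy of $u$ on a dyadic interval is the difference of the Haar functions of its halves. Thus $G_R=2^{m/2}W(u_R)$ are independent standard normal variables. Projecting $I_{[0,x]}$ on the span of the $u_R$ and using \eqref{e:uv}, we obtain
\[
B(x)=4^{-d}2^{-m/2}\sum_{R\in\cR}G_Rv_R(x)+B'(x),
\]
where $B'$ is a continuous centered Gaussian process independent of $G=(G_R)$. By the inequality of \citet{Anderson55}, a translation cannot increase the centered Gaussian measure of a symmetric convex set. Conditioning on $B'$ therefore gives
\begin{equation}
\Pr\Big(\sup_U|B|\leq\epsilon\Big)\leq\Pr\Big\{\sup_{x\in U}\Big|\sum_RG_Rv_R(x)\Big|\leq4^d2^{m/2}\epsilon\Big\}.
\label{e:anderson}
\end{equation}

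Let $\Phi(G)=\sup_{z\in\cT}\langle G,z\rangle$, with $\cT$ as in Lemma \ref{l:product}. Every $z\in\cT$ is the coefficient vector of a probability measure, so
\[
\Phi(G)\leq\sup_{x\in U}\sum_RG_Rv_R(x).
\]
The vector $G$ has the law of $(\xi_R|G_R|)$. Jensen's inequality and Lemma \ref{l:product} give
\[
E\Phi(G)\geq(2/\pi)^{1/2}E\Phi(\xi)\geq2c_3\sigma K^{1/2}
\]
for a constant $c_3>0$. The function $\Phi$ is $\Lambda\sigma$-Lipschitz. The Gaussian concentration inequality \citep{BLM13} then yields
\[
\Pr\{\Phi(G)\leq c_3\sigma K^{1/2}\}\leq\exp\Big\{-\frac{c_3^2\sigma^2K}{2(\Lambda\sigma)^2}\Big\}=\exp\Big(-\frac{c_3^2K}{2\Lambda^2}\Big).
\]

Put $\epsilon_m=4^{-d}2^{-m/2}c_3\sigma K^{1/2}$. By \eqref{e:anderson}, $-\log\Pr(\sup_U|B|\leq\epsilon_m)\gtrsim K$. By \eqref{e:scales}, $\epsilon_m\asymp2^{-m/2}m^{d/2}$, and hence
\[
K\asymp2^mm^{d-1}\asymp\epsilon_m^{-2}\{\log(1/\epsilon_m)\}^{2d-1}.
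\]
Since $\epsilon_{m+1}\asymp\epsilon_m$, monotonicity extends the bound to all sufficiently small $\epsilon$. \qed

\end{document}
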